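\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\providecommand{\abs}[1]{\lvert#1\rvert}
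\providecommand{\norm}[1]{\lVert#1\rVert}
\providecommand{\ip}[1]{\langle#1\rangle}

\begin{document}
\title[Weak type estimates for operator-valued functions]
{On weak type-$(1,1)$ estimates for Bochner--Riesz means, spectral multipliers, and Riesz transforms of operator-valued functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bochner--Riesz means at the critical index $\frac{n-1}2$ are of weak type-$(1,1)$ on functions with values in an arbitrary semifinite von Neumann algebra, both on $\bR^n$ and on closed manifolds.
This is the noncommutative form of the theorems of Christ and of Christ and Sogge, and it implies that the critical means of every integrable element of a quantum torus converge in measure.
The same estimate is obtained for H\"ormander type and oscillating spectral multipliers, Riesz transforms, and holomorphic functional calculi under Gaussian upper bounds.
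No regularity of the heat kernel is assumed.
\end{abstract}
\maketitle

\section{Introduction and main results}
Let $(X,d)$ be a metric space with a Borel measure $\mu$.
We assume that the volume $V(x,r)=\mu(B(x,r))$ of every ball is positive and finite and satisfies the doubling condition
\begin{equation}\label{eq-doubling}
V(x,tr)\le C_0\,t^n\,V(x,r),\quad \forall x\in X,\quad\forall r>0,\quad \forall t\ge 1
\end{equation}
for some real numbers $n, C_0>0$.
Let $L$ be a nonnegative self-adjoint operator on $L^2(X)$ such that the kernel $H_t$ of $e^{-tL}$ obeys the Gaussian upper bound
\begin{equation}\label{eq-gauss}
\abs{H_t(x,y)}\le \frac{C_0}{V(y,\sqrt t)}\exp\left(-\frac{d(x,y)^2}{C_0t}\right),\quad\forall t>0.
\end{equation}
Many operators built from $L$ map $L^1$ into weak $L^1$ although their kernels are not Calder\'on--Zygmund kernels.
In some cases the kernel oscillates too much, as for the strongly singular integrals of Fefferman~\cite{Fe70} and the Bochner--Riesz means at the critical index, which were treated by Christ~\cite{Ch88} on $\bR^n$ and by Christ and Sogge~\cite{CS88} on closed manifolds.
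In other cases it need not be continuous, as for spectral multipliers and Riesz transforms of a general $L$; see \cite{DR96, DM99, CD99, DOS02, Si04}.

We are concerned with the question of whether these theorems survive when the functions take values in matrices of arbitrary size or, more generally, in a von Neumann algebra $\cM$ with a normal faithful semifinite trace $\tau$.
Let $\cN=L^\infty(X)\,\bar\otimes\,\cM$, equipped with the trace $\varphi=\int_X\tau(\cdot)\,d\mu$.
We write
\[
\norm{f}_p=\varphi(\abs{f}^p)^{1/p},\qquad
\varphi\{\abs{f}>\lambda\}=\varphi\bigl(\one_{(\lambda,\infty)}(\abs{f})\bigr).
\]
A bounded operator $T$ on $L^2(X)$ acts on $L^2(\cN)=L^2(X)\otimes L^2(\cM)$ as $T\otimes \mathrm{id}$, which we again call $T$.

\begin{definition}
For a bounded operator $T$ on $L^2(X)$, we denote by $[T]\in[0,\infty]$ the least constant such that
\[
\varphi\{\abs{Tf}>\lambda\}\le \frac{[T]}{\lambda}\,\norm{f}_1
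\]
for all $(\cM,\tau)$, all $f\in L^1(\cN)\cap L^2(\cN)$, and all $\lambda>0$.
\end{definition}

For functions with values in $N\times N$ matrices, this inequality reads
\[
\int_X \#\{i: s_i(Tf(x))>\lambda\}\,d\mu(x)\le \frac{[T]}\lambda\int_X\tr\abs{f(x)}\,d\mu(x),
\]
where $s_i$ are the singular values, and the point is that the constant is independent of $N$.

Parcet~\cite{Pa09} proved that $[T]<\infty$ for Calder\'on--Zygmund operators with H\"older continuous kernels.
His theorem was the key to the solution of the Nazarov--Peller conjecture in \cite{CPSZ19}.
Cadilhac, Conde-Alonso, and Parcet~\cite{CCP22} relaxed the smoothness to an $L^2$ form of H\"ormander's condition; see also \cite{HLX23}.
Very recently, Hong, Wang, Wang, and Xu reached convolution kernels satisfying H\"ormander's condition~\cite{HWWX26a} and rough singular integrals~\cite{HWWX26b}.
These theorems do not apply to the two classes of operators described above.
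For Bochner--Riesz means, the noncommutative results of Chen, Xu, and Yin~\cite{CXY13} and Lai~\cite{La22} concern orders above the critical one, and the sharp noncommutative bounds for Schr\"odinger groups in \cite{FHW} are $L^p$ bounds with $1<p<\infty$.
To our knowledge, it has remained open whether Christ's theorem holds for operator-valued functions, even in the plane.
Our first result says that it does.

\begin{theorem}\label{thm-br}
Let $\delta>0$. Suppose that
\begin{equation}\label{eq-cluster}
\bigl\lVert\one_{[s,s+1/r]}(\sqrt L)h\bigr\rVert_2^2\le C_1\frac{(1+rs)^{2\delta}}{V(x,r)}\,\norm{h}_1^2
\end{equation}
whenever $s\ge0$, $0<r\le 3\diam X$, and $h\in L^2(X)$ vanishes outside $B(x,2r)$.
Then
\[
\sup_{R>0}\,\bigl[(1-L/R^2)_+^\delta\bigr]\le C(n,C_0,C_1,\delta).
\]
In particular, this holds with $\delta=\frac{n-1}2$ if $L=-\Delta$ on $\bR^n$ or on a closed connected Riemannian manifold of dimension $n$, where $n\ge2$.
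\end{theorem}

On $\bR^n$, the order $\frac{n-1}2$ cannot be lowered even for scalar functions.
The next two theorems require nothing beyond \eqref{eq-doubling} and \eqref{eq-gauss}.
We fix $\psi\in C_c^\infty((\frac12,2))$ such that $\sum_{j\in\bZ}\psi(2^{-j}\xi)=1$ for $\xi>0$.

\begin{theorem}\label{thm-mult}
Let $\alpha>\frac n2$, $\sigma\ge0$, and $\theta\in[0,\infty)\setminus\{1\}$, and set $\omega_j=1+\sigma2^{j\theta}$.
Suppose that $m:[0,\infty)\to\bC$ satisfies $\abs{m(0)}\le1$ and
\begin{equation}\label{eq-symbol}
\norm{\psi\, m(2^j\cdot)}_{L^\infty}\le\omega_j^{-n/2},\qquad
\norm{\psi\, m(2^j\cdot)}_{C^\alpha}\le\omega_j^{\alpha-n/2},\qquad\forall j\in\bZ.
\end{equation}
Then $[m(\sqrt L)]\le C(n,C_0,\alpha,\theta)$.
\end{theorem}

When $\sigma=0$, \eqref{eq-symbol} is the H\"ormander type condition of \cite{DOS02}.
The range $0<\theta<1$ contains Fefferman's multipliers.
The choices $(\theta,\sigma)=(0,\abs{t})$ and $(\theta,\sigma)=(2,\abs{t})$ give
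\[
[L^{it}]+\bigl[e^{itL}(1+L)^{-n/2}\bigr]\le C(1+\abs{t})^{n/2},\quad\forall t\in\bR;
\]
for scalar functions, see \cite{SW01} and \cite{CDLSY}, respectively.

\begin{theorem}\label{thm-riesz}
Let $\gamma>0$ and let $D$ be a linear map from the domain of $L^{\gamma/2}$ to $L^2(X)$ such that $\norm{Du}_2\le\norm{L^{\gamma/2}u}_2$.
Suppose that $D$ is local, that is, $Du=0$ a.e.\ in every open set in which $u=0$ a.e.
Then $[DL^{-\gamma/2}]\le C(n,C_0,\gamma)$.
\end{theorem}

Here $DL^{-\gamma/2}$ is the contraction $W$ on $L^2(X)$ that vanishes on $\ker L$ and satisfies $WL^{\gamma/2}=D$.
The theorem applies to the component of $\nabla(-\Delta)^{-1/2}$ along any bounded measurable vector field on the manifolds considered by Coulhon and Duong~\cite{CD99}.
It also applies to $\partial_iL^{-1/2}$ for $L=-\operatorname{div}(A\nabla)+v$ on $\bR^n$, where $A$ is real, symmetric, bounded, measurable, and uniformly elliptic and $0\le v\in L^1_{\rm loc}$.

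The proofs start from the projections of Cuculescu~\cite{Cu71} and the splitting of $f$ used in \cite{CCP22}.
Its bad pieces contain off-diagonal terms which lack the $L^1$ bound that the scalar arguments rely on.
We get around this in two steps.
First, by a variant of the Cauchy--Schwarz argument in \cite{CCP22}, every linear map from $L^1$ into a Hilbert space acts on a bad piece as if that bound were true.
This makes available the $L^2$ method of Fefferman and Christ, in the form based on finite propagation speed that is due to Tao~\cite{Ta96}; see also \cite{SW01, Si04, COSY16}.
Second, following Duong and McIntosh~\cite{DM99}, we mollify each bad piece at its own scale.
For scalar functions the sum of the mollified pieces is controlled in $L^2$.
We control it only in $L^{4/3}$, but this suffices to bound $[T]$ by a constant plus a small multiple of $[T]$.

\begin{remark}
All our theorems follow from one criterion, Proposition~\ref{prop-crit}.
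Its off-diagonal hypothesis is stated with square means over annuli.
We do not claim that it holds under the weaker $L^1$ condition of \cite{DM99}.
\end{remark}

Theorems \ref{thm-br}, \ref{thm-mult}, and \ref{thm-riesz} are proved in Section~\ref{sec2}.
In Section~\ref{sec3} we drop self-adjointness and treat holomorphic functions of $L$.
Section~\ref{sec4} contains an application to quantum tori and Schur multipliers.

\section{Proof of main theorems}\label{sec2}
We write $a\lesssim b$ if $a\le Cb$ with a constant $C$ that depends only on the fixed parameters of the statement being proved, and $a\sim b$ if $a\lesssim b\lesssim a$.

By \cite{Ch90} and \cite[Theorem~2.2]{HK12}, there are Borel partitions $\cD_k$, $k\in\bZ$, of $X$ into ``cubes'' such that $\cD_{k+1}$ refines $\cD_k$ and each $Q\in\cD_k$ satisfies
\[
B(x_Q,\tfrac13\ell(Q))\subset Q\subset B(x_Q,2\ell(Q)),\qquad \ell(Q):=16^{-k},
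\]
for some point $x_Q$.
A cube is always considered together with its generation $k$, and $\hat Q$ denotes its parent.
By \eqref{eq-doubling}, we have $\mu(\hat Q)\sim\mu(Q)\sim V(y,\ell(Q))$ for $y\in Q$.
We set
\[
f_Q=\frac1{\mu(Q)}\int_Qf\,d\mu,\qquad
\phi_Q(x)=\left(1+\frac{d(x,x_Q)}{\ell(Q)}\right)^{-n-1},
\]
and note that $\int_X\phi_Q\,d\mu\lesssim\mu(Q)$.
A \emph{step function} of generation $k$ is a finite sum $\sum_I\one_Ia_I$ with $I\in\cD_k$ and $a_I\in\cM\cap L^1(\cM)$.
By martingale convergence and truncation, positive step functions are dense in the positive cone of $L^1(\cN)\cap L^2(\cN)$.

\subsection{Preliminary lemmas}
Besides the inequalities of H\"older and Chebyshev, we use the standard facts (see \cite{FK86})
\begin{align}
\label{eq-sum}
\varphi\{\abs{g_1+g_2}>\lambda_1+\lambda_2\}&\le\varphi\{\abs{g_1}>\lambda_1\}+\varphi\{\abs{g_2}>\lambda_2\},\\
\label{eq-proj}
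\varphi\{\abs{g}>\lambda\}&\le\varphi\{\abs{\zeta g\zeta}>\lambda\}+2\varphi(1-\zeta),
\end{align}
where $\zeta\in\cN$ is any projection.

\begin{lemma}\label{lem-soft}
We have $[T]\le\norm{T}_{L^1(X)\to L^1(X)}$ and $[T_1+T_2]\le2[T_1]+2[T_2]$.
If a sequence $T_i$ converges strongly to $T$ on $L^2(X)$, then $[T]\le\liminf_i\,[T_i]$.
\end{lemma}
\begin{proof}
If $g_i\to g$ in $L^2(\cN)$ and $\lambda'<\lambda$, then $\varphi\{\abs{g}>\lambda\}\le\liminf_i\varphi\{\abs{g_i}>\lambda'\}$ by \eqref{eq-sum}.
This gives the last assertion, and shows that $[T]$ may be computed on step functions.
For these, $\norm{Tf}_1\le\sum_I\norm{T\one_I}_1\norm{a_I}_1$, which gives the first assertion.
The second one follows from \eqref{eq-sum}.
\end{proof}

In the rest of this subsection, $f$ is a positive step function of generation $k_1$ such that, for some $k_0<k_1$,
\begin{equation}\label{eq-start}
f_Q\le1,\quad\forall Q\in\cD_{k_0}.
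\end{equation}
Cuculescu's projections are defined by $q_Q=1$ for $Q\in\cD_{k_0}$ and
\[
p_Q=\one_{(1,\infty)}(q_{\hat Q}f_Qq_{\hat Q}),\qquad q_Q=q_{\hat Q}-p_Q\qquad\text{for }Q\in\cD_k,\ k_0<k\le k_1.
\]
Let $\cQ$ be the finite family of cubes with $p_Q\ne0$.
By construction, $q_Qf_Qq_Q\le1$ and $\tau(p_Q)\le\tau(p_Qf_Q)$.
Since $f_Q\lesssim f_{\hat Q}$ and since $\sum_Q\one_Qp_Q$ telescopes, we obtain
\begin{equation}\label{eq-cuc}
q_{\hat Q}f_Qq_{\hat Q}\lesssim1,\qquad
\sum_{Q\in\cQ}\one_Qp_Q\le1,\qquad
\sum_{Q\in\cQ}\mu(Q)\tau(p_Q)\le\norm{f}_1.
\end{equation}
Telescoping once more, we write
\begin{equation}\label{eq-cz}
f=g+\sum_{Q\in\cQ}b_Q,\qquad
g=\sum_{I\in\cD_{k_1}}\one_Iq_Ifq_I,\qquad
b_Q=\one_Q(q_{\hat Q}fq_{\hat Q}-q_Qfq_Q).
\end{equation}
Then $0\le g\le1$, so that $\norm{g}_2^2\le\norm{g}_1\le\norm{f}_1$. Moreover,
\[
b_Q=\beta_Q+\beta_Q^*,\quad\text{where }\ \beta_Q=\one_Q\,p_Qfw_Q,\quad w_Q=q_Q+\tfrac12p_Q.
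\]

The scalar estimate $\norm{\beta_Q}_1\lesssim\mu(Q)\tau(p_Q)$ is false for matrices.
For example, suppose that $q_{\hat Q}=1$ and $f=vv^*$ on $Q$, where $v=(\sqrt2,\epsilon_1,\ldots,\epsilon_N)^\top$ and the $\epsilon_i$ are independent random signs.
Then $p_Q$ has rank one, while $\norm{\beta_Q}_1\ge\sqrt N\mu(Q)$.
The following lemma is our substitute; compare the treatment of the off-diagonal terms in \cite{CCP22}.

\begin{lemma}\label{lem-hilbert}
Let $Q\in\cQ$ and let $U$ be a linear map from the span of $\{\one_I: I\in\cD_{k_1},\,I\subset Q\}$ to a Hilbert space $\cH$ such that $\norm{U\one_I}\le\mu(I)$ for each $I$.
Then
\[
\norm{U\beta_Q}_{\cH\otimes L^2(\cM)}+\norm{U\beta_Q^*}_{\cH\otimes L^2(\cM)}\lesssim\mu(Q)\,\tau(p_Q)^{1/2}.
\]
\end{lemma}
\begin{proof}
We may assume that $\cH=\bC^N$.
Write $U\one_I=\mu(I)u_I$, where $u_I$ is a column vector of length at most one, and set $c_I=\mu(I)f_I\ge0$, so that $\sum_Ic_I=\mu(Q)f_Q$.
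Then
\[
U\beta_Q^*=\sum_Iu_I\otimes w_Qc_Ip_Q=YZ,
\]
where $Y$ is the matrix over $\cM$ whose $I$th column is $u_I\otimes w_Qc_I^{1/2}$, and $Z$ is the column with entries $c_I^{1/2}p_Q$.
Since $u_Iu_I^*\le1$, $w_Q=w_Qq_{\hat Q}$, and $p_Q\le q_{\hat Q}$, the first inequality in \eqref{eq-cuc} yields
\begin{gather*}
YY^*=\sum_Iu_Iu_I^*\otimes w_Qc_Iw_Q\le\mu(Q)\,1\otimes w_Qf_Qw_Q\lesssim\mu(Q),\\
\norm{Z}_2^2=\mu(Q)\,\tau(p_Qf_Qp_Q)\lesssim\mu(Q)\,\tau(p_Q).
\end{gather*}
The bound for $U\beta_Q^*$ follows from $\norm{YZ}_2\le\norm{Y}_\infty\norm{Z}_2$.
To bound $U\beta_Q$, we replace $u_I$ by $\bar u_I$ and take the adjoint of each entry.
\end{proof}

\begin{lemma}\label{lem-43}
For $Q\in\cQ$, let $A_Q:L^2(Q)\to L^2(X)$ be a linear map such that $\abs{A_Qh}\le\phi_Q\,\mu(Q)^{-1}\norm{h}_1$ a.e.
Then $G=\sum_{Q\in\cQ}A_Qb_Q$ satisfies $\norm{G}_{4/3}^{4/3}\lesssim\norm{f}_1$.
\end{lemma}
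\begin{proof}
We first show that $\Theta=\sum_Q\phi_Qp_Q$ satisfies
\begin{equation}\label{eq-theta}
\norm{\Theta}_2^2\lesssim\norm{f}_1.
\end{equation}
For $l\ge0$, let $B_Q^l=B(x_Q,2^l\ell(Q))$ and $\Theta_l=\sum_Q\one_{B^l_Q}p_Q$.
If $\ell(Q')\le\ell(Q)$ and $B_{Q'}^l$ meets $B_Q^l$, then $Q'\subset B_Q^{l+2}$.
Since $\tau(p_Qp_{Q'})\ge0$, we get from \eqref{eq-doubling} and \eqref{eq-cuc} that
\begin{align*}
\norm{\Theta_l}_2^2
&\lesssim2^{ln}\sum_Q\sum_{Q'\subset B_Q^{l+2}}\mu(Q')\tau(p_Qp_{Q'})
\le2^{ln}\sum_Q\int_{B_Q^{l+2}}\tau\Bigl(p_Q\sum_{Q'}\one_{Q'}p_{Q'}\Bigr)d\mu\\
&\lesssim2^{2ln}\sum_Q\mu(Q)\tau(p_Q)\le2^{2ln}\norm{f}_1.
\end{align*}
As $0\le\Theta\lesssim\sum_l2^{-l(n+1)}\Theta_l$, this proves \eqref{eq-theta}.

Next, for a.e.\ $x$, Lemma~\ref{lem-hilbert} with $\cH=\bC$ gives
\[
\norm{A_Q\beta_Q(x)}_{L^2(\cM)}\lesssim\phi_Q(x)\,\tau(p_Q)^{1/2}.
\]
We write $A_Q\beta_Q=(\phi_Q^{1/2}p_Q)(\phi_Q^{-1/2}A_Q\beta_Q)$ and regard the sum over $Q$ as the product of a row and a column.
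H\"older's inequality with $\frac34=\frac14+\frac12$ then shows that
\begin{align*}
\Bigl\lVert\sum_QA_Q\beta_Q\Bigr\rVert_{4/3}
&\le\norm{\Theta^{1/2}}_4\Bigl(\sum_Q\norm{\phi_Q^{-1/2}A_Q\beta_Q}_2^2\Bigr)^{1/2}\\
&\lesssim\norm{f}_1^{1/4}\Bigl(\sum_Q\mu(Q)\tau(p_Q)\Bigr)^{1/2}\le\norm{f}_1^{3/4}.
\end{align*}
The sum of $A_Q\beta_Q^*=(A_Q\beta_Q^*)p_Q$ is estimated in the same way, with the two factors in the opposite order.
\end{proof}

\subsection{A weak type criterion}
Given $\kappa\ge4$, we set $B_Q=B(x_Q,\kappa\ell(Q))$ and $C_Q^l=2^lB_Q\setminus2^{l-1}B_Q$ for $l\ge1$.

\begin{proposition}\label{prop-crit}
Let $T$ be an operator of norm at most $K$ on $L^2(X)$ which is also bounded on $L^1(X)$.
Suppose that for every cube $Q\ne X$ there are linear maps $A_Q,S_Q,R_Q,U_Q:L^2(Q)\to L^2(X)$ such that
\[
Th=TA_Qh+S_Qh+R_Qh,\quad\forall h\in L^2(Q),
\]
and the following conditions hold.
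\begin{enumerate}[\upshape(a)]
\item
$\abs{A_Qh}\le K\phi_Q\,\mu(Q)^{-1}\norm{h}_1$ a.e.
\item
$\sum_{l\ge1}\mu(C_Q^l)^{1/2}\,\norm{S_Q}_{L^1(Q)\to L^2(C_Q^l)}\le K$.
\item
$\norm{U_Qh}_2^2\le K\mu(Q)^{-1}\norm{h}_1^2$, and $\norm{\sum_QR_Qh_Q}_2^2\le\sum_Q\norm{U_Qh_Q}_2^2$ for every finite family of functions $h_Q\in L^2(Q)$.
\end{enumerate}
Then $[T]\le C(n,C_0,\kappa,K)$.
In particular, the bound does not involve the norm of $T$ on $L^1(X)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem-soft}, $[T]$ is finite.
We claim that for every positive step function $f$ and every $N\ge1$,
\begin{equation}\label{eq-claim}
\varphi\{\abs{Tf}>4\}\lesssim\bigl(N^{2/3}+N^{-1/3}[T]\bigr)\norm{f}_1.
\end{equation}
Every $f\in L^1(\cN)\cap L^2(\cN)$ has the form $f_1-f_2+if_3-if_4$ with $f_j\ge0$ in the same space and $\norm{f_j}_1\le\norm{f}_1$.
Hence, by density and homogeneity, \eqref{eq-claim} implies $[T]\le C(N^{2/3}+N^{-1/3}[T])$, and the proposition follows on taking $N$ large.

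We may assume \eqref{eq-start}.
Indeed, if $\mu(X)=\infty$, it holds once $-k_0$ is large, because $f$ is bounded and has bounded support.
If $\mu(X)<\infty$, then $X$ is bounded by \eqref{eq-doubling}, and we choose $k_0$ with $\cD_{k_0}=\{X\}$.
The projection $q=\one_{[0,1]}(f_X)$ satisfies $\mu(X)\tau(1-q)\le\norm{f}_1$ and $q(Tf)q=T(qfq)$, so \eqref{eq-proj} allows us to replace $f$ by $qfq$.
In both cases no cube of $\cQ$ equals $X$.

Let $G=\sum_QA_Qb_Q\in L^2(\cN)$, and split it as $G'+G''$ with $G'=G\one_{[0,N]}(\abs{G})$.
By \eqref{eq-cz},
\begin{equation}\label{eq-four}
Tf=T(g+G')+TG''+\sum_QS_Qb_Q+\sum_QR_Qb_Q.
\end{equation}
Lemma~\ref{lem-43} gives $\norm{G'}_2^2\lesssim N^{2/3}\norm{f}_1$ and $\norm{G''}_1\lesssim N^{-1/3}\norm{f}_1$.
Therefore,
\[
\varphi\{\abs{T(g+G')}>1\}\lesssim N^{2/3}\norm{f}_1,\qquad
\varphi\{\abs{TG''}>1\}\lesssim N^{-1/3}[T]\,\norm{f}_1.
\]

For the third term in \eqref{eq-four}, we define a projection $\zeta\in\cN$ by
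\[
1-\zeta(x)=\bigvee\{p_Q:Q\in\cQ,\ x\in B_Q\}.
\]
Then $\varphi(1-\zeta)\le\sum_Q\mu(B_Q)\tau(p_Q)\lesssim\norm{f}_1$.
Since $S_Q\beta_Q=p_QS_Q\beta_Q$ and $S_Q\beta_Q^*=(S_Q\beta_Q^*)p_Q$, the function $\zeta(S_Qb_Q)\zeta$ vanishes on $B_Q$.
On the annulus $C_Q^l$, H\"older's inequality and Lemma~\ref{lem-hilbert} give
\begin{align*}
\norm{\one_{C_Q^l}S_Q\beta_Q}_1
&\le\bigl(\mu(C_Q^l)\tau(p_Q)\bigr)^{1/2}\norm{\one_{C_Q^l}S_Q\beta_Q}_2\\
&\lesssim\mu(Q)\tau(p_Q)\,\mu(C_Q^l)^{1/2}\norm{S_Q}_{L^1(Q)\to L^2(C_Q^l)},
\end{align*}
and likewise for $\beta_Q^*$.
By (b) and \eqref{eq-cuc}, we have $\norm{\zeta(\sum_QS_Qb_Q)\zeta}_1\lesssim\norm{f}_1$, and \eqref{eq-proj} yields
\[
\varphi\Bigl\{\Bigl\lvert\sum_QS_Qb_Q\Bigr\rvert>1\Bigr\}\lesssim\norm{f}_1.
\]

Finally, the second inequality in (c) extends to functions with values in $L^2(\cM)$, as is seen by expanding them in an orthonormal basis.
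By Lemma~\ref{lem-hilbert},
\[
\Bigl\lVert\sum_QR_Qb_Q\Bigr\rVert_2^2\le\sum_Q\norm{U_Qb_Q}_2^2\lesssim\sum_Q\mu(Q)\tau(p_Q)\le\norm{f}_1.
\]
Combining the four estimates by means of \eqref{eq-sum}, we obtain \eqref{eq-claim}.
\end{proof}

We now specialize to functions of $L$.
Below, either $\gamma$, $D$, and $W=DL^{-\gamma/2}$ are as in Theorem~\ref{thm-riesz}, or $\gamma=0$ and $D=W=\mathrm{id}$.
Let $\cB_r$ be the class of bounded even continuous functions $F$ on $\bR$ whose Fourier transform $\hat F(t)=\int F(\xi)e^{-it\xi}\,d\xi$ is supported in $[-r,r]$ as a distribution.

We fix an even Schwartz function $\rho\in\cB_1$ such that $\hat\rho\ge0$ and $\hat\rho=1$ near the origin.
Thus $\int\rho=1$ and all the higher moments of $\rho$ vanish.
We also fix $M>n+1$; in the proof of Theorem~\ref{thm-br} we require in addition that $M>2\delta+1$.
Set
\[
\rho_r(\xi)=r\rho(r\xi),\qquad \Phi=\rho/\rho(0),\qquad\Psi=(1+\abs{\cdot})^{-M}*\Phi(\cdot/2)^2.
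\]
Then $\Phi,\Psi\in\cB_1$, $\abs{1-\Phi(\xi)}\lesssim\min(1,\xi^2)$, and $\Psi(\xi)\sim(1+\abs{\xi})^{-M}$.

\begin{lemma}\label{lem-spec}
There is a constant $c_0=c_0(C_0)$ such that the following hold.
\begin{enumerate}[\upshape(i)]
\item
If $F\in\cB_r$ and $h\in L^2(X)$ vanishes outside $E$, then $F(\sqrt L)h=0$ a.e.\ in $\{x:d(x,E)>c_0r\}$.
\item
If $\abs{F(\xi)}^2\le(1+r\xi)^{-M}$ for $\xi\ge0$, then
\[
\norm{F(\sqrt L)h}_2\lesssim\int_XV(y,r)^{-1/2}\abs{h(y)}\,d\mu(y).
\]
\item
If $F\in\cB_r$ for some $r$ and $\xi^\gamma F(\xi)=O(\xi^{-M})$ as $\xi\to\infty$, then $DF(\sqrt L)$ is bounded on $L^1(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Schur's test, \eqref{eq-doubling} and \eqref{eq-gauss} imply the Davies--Gaffney estimate.
The latter is equivalent to the finite propagation speed of $\cos(t\sqrt L)$, which is assertion (i) for $F(\xi)=\cos(t\xi)$ and $r=\abs{t}$; see \cite[Theorem~2]{Si04} and \cite[Section~3]{CoS08}.
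Fourier inversion gives (i) for $F(\xi)\Phi(\epsilon\xi)$ with $r+\epsilon$ in place of $r$, and we let $\epsilon\to0$.

For (ii), we have
\[
\norm{F(\sqrt L)h}_2\le\norm{(1+r^2L)^{-M/4}h}_2\lesssim\int_0^\infty t^{M/4-1}e^{-t}\norm{e^{-tr^2L}h}_2\,dt.
\]
It remains to note that $\norm{H_{tr^2}(\cdot,y)}_2\lesssim(1+t^{-n/4})V(y,r)^{-1/2}$ and $M>n$.

For (iii), it suffices to consider $h\in L^2(Q)$ with $Q\in\cD_0$.
By (i) and the locality of $D$, the function $DF(\sqrt L)h$ is supported in a set of measure at most $C_F\,\mu(Q)$.
By (ii), its $L^2$ norm is at most $C_F\,\mu(Q)^{-1/2}\norm{h}_1$.
\end{proof}

Let $\cR=\{16^k:k\in\bZ\}\cap(0,3\diam X]$, so that $\ell(Q)\in\cR$ for every cube $Q\ne X$.
We shall often use that, for each $\epsilon>0$,
\begin{equation}\label{eq-geom}
\sup_{u>0}\,\sum_{r\in\cR}\min\bigl(ru,(ru)^{-1}\bigr)^\epsilon<\infty.
\end{equation}

\begin{lemma}\label{lem-mult}
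Let $m$ be a Borel function on $[0,\infty)$ such that $\abs{m}\le K$ and $T=Wm(\sqrt L)$ is bounded on $L^1(X)$.
Suppose that for each $r\in\cR$ there are $s_r,N_r\in\cB_{3r}$ with $N_r>0$ such that the functions
\[
e_r(\xi)=m(\xi)\bigl(1-\Phi(r\xi)\bigr)-\xi^\gamma s_r(\xi)
\]
satisfy
\begin{equation}\label{eq-orth}
\sum_{r\in\cR}\frac{\abs{e_r(\xi)}^2}{N_r(\xi)}\le K,\quad\forall\xi\ge0,
\end{equation}
and such that, whenever $\ell(Q)=r$ and $h\in L^2(Q)$,
\begin{equation}\label{eq-local}
\ip{N_r(\sqrt L)h,h}\le K\mu(Q)^{-1}\norm{h}_1^2.
\end{equation}
Then $[T]\le C(n,C_0,K)$.
\end{lemma}
\begin{proof}
By \eqref{eq-orth}, $e_r$ is bounded, and hence so is $\xi^\gamma s_r(\xi)$.
For a cube $Q$ with $\ell(Q)=r$, we apply Proposition~\ref{prop-crit} with $\kappa=4+3c_0$ and
\[
A_Q=\Phi(r\sqrt L),\qquad S_Q=Ds_r(\sqrt L),\qquad R_Q=We_r(\sqrt L).
\]
Let $h\in L^2(Q)$.
By Lemma~\ref{lem-spec}(i), both $A_Qh$ and $S_Qh$ vanish outside $B_Q$, so (b) is trivial.
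For $h'\in L^2(B_Q)$, Lemma~\ref{lem-spec}(ii) gives
\[
\abs{\ip{A_Qh,h'}}\le\bigl\lVert\abs{\Phi}^{1/2}(r\sqrt L)h\bigr\rVert_2\,\bigl\lVert\abs{\Phi}^{1/2}(r\sqrt L)h'\bigr\rVert_2\lesssim\mu(Q)^{-1}\norm{h}_1\norm{h'}_1,
\]
which proves (a).

To check (c), we put $h_r=\sum_{\ell(Q)=r}h_Q$.
For $u\in L^2(X)$, \eqref{eq-orth} yields
\begin{align*}
\Bigl\lvert\sum_r\ip{e_r(\sqrt L)h_r,u}\Bigr\rvert
&\le\sum_r\norm{N_r^{1/2}(\sqrt L)h_r}_2\,\norm{(\bar e_rN_r^{-1/2})(\sqrt L)u}_2\\
&\le K^{1/2}\norm{u}_2\Bigl(\sum_r\ip{N_r(\sqrt L)h_r,h_r}\Bigr)^{1/2}.
\end{align*}
By Lemma~\ref{lem-spec}(i) and \eqref{eq-doubling}, for each $Q$ with $\ell(Q)=r$ we have $\ip{N_r(\sqrt L)h_Q,h_{Q'}}=0$ for all but boundedly many cubes $Q'$ of the same generation.
Therefore,
\[
\Bigl\lVert\sum_QR_Qh_Q\Bigr\rVert_2^2\lesssim\sum_Q\norm{N_{\ell(Q)}^{1/2}(\sqrt L)h_Q}_2^2.
\]
In view of \eqref{eq-local}, condition (c) holds with $U_Q=CN_{\ell(Q)}^{1/2}(\sqrt L)$.
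\end{proof}

\subsection{Proof of Theorem~\ref{thm-br}}
Let $m(\xi)=(1-\xi^2/R^2)_+^\delta$ and $\delta'=\min(\delta,1)$.
As in \cite{Ta96}, we approximate $m$ by band-limited functions in such a way that the error vanishes at $\xi=R$.
Put
\[
\eta_0=(\cdot)_+^\delta*\rho,\qquad\eta=\eta_0-\eta_0(0)\Phi,\qquad\varepsilon(u)=u_+^\delta-\eta(u).
\]
The function $\eta$ is smooth, $\eta(0)=0$, and $\hat\eta$ is supported in $[-1,1]$.
By Taylor's formula and the vanishing of the moments of $\rho$, the function $\varepsilon$ decreases rapidly at infinity.
Thus, for every $N$,
\begin{equation}\label{eq-eps}
\abs{\varepsilon(u)}\le C_N\min(\abs{u}^{\delta'},\abs{u}^{-N}).
\end{equation}
For $r\ge1/R$, we write $u=r(R-\xi)$ and $v=r(R+\xi)$, and define the even function
\[
m_r(\xi)=(rR)^{-2\delta}\eta(u)\eta(v),
\]
whose Fourier transform is supported in $[-2r,2r]$.
For $\xi\ge0$, we have $\max(1,\abs{u})\le v\le rR(2+\abs{u})$ and
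\[
m(\xi)-m_r(\xi)=(rR)^{-2\delta}\bigl(\varepsilon(u)v^\delta+\eta(u)\varepsilon(v)\bigr).
\]
Since $\abs{\eta(u)}\lesssim\abs{u}$ for $\abs{u}\le1$ and $\abs{\eta(u)}\lesssim\abs{u}^\delta$ for $\abs{u}\ge1$, it follows from \eqref{eq-eps} that
\begin{equation}\label{eq-brerr}
\abs{m(\xi)-m_r(\xi)}\lesssim(rR)^{-\delta}\min(\abs{u}^{\delta'},\abs{u}^{-M}),\quad\forall\xi\ge0.
\end{equation}
For fixed $\xi$, the right-hand side is nonincreasing in $r$, because $\delta'\le\delta$.
We also see from \eqref{eq-brerr} that $\abs{m_r(\xi)}\lesssim(1+\abs{\xi}/R)^{-M}$ and that $m_r\to m$ uniformly as $r\to\infty$.
By Lemma~\ref{lem-soft}, it suffices to bound $[m_{r_0}(\sqrt L)]$ uniformly in $r_0\ge1/R$.
This operator is bounded on $L^1(X)$ by Lemma~\ref{lem-spec}(iii), and we apply Lemma~\ref{lem-mult} to it with $\gamma=0$.

For $r<1/R$, we take $s_r=0$ and $N_r(\xi)=\Psi(r\xi)$.
Then \eqref{eq-local} follows from Lemma~\ref{lem-spec}(ii).
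Moreover, $\abs{e_r(\xi)}\lesssim\min(1,r\xi)(1+r\xi)^{-M}$, so that
\[
\abs{e_r(\xi)}^2/N_r(\xi)\lesssim\min\bigl(r\xi,(r\xi)^{-1}\bigr).
\]
For $r\ge1/R$, we take
\[
s_r(\xi)=\bigl(1-\Phi(r\xi)\bigr)m_{\min(r,r_0)}(\xi),\qquad N_r(\xi)=(rR)^{-2\delta}\bigl(\Psi(u)+\Psi(v)\bigr).
\]
Then $N_r(\xi)\sim(rR)^{-2\delta}(1+\abs{u})^{-M}$ for $\xi\ge0$.
We have $e_r=0$ if $r\ge r_0$.
If $r<r_0$, the monotonicity just noted shows that $e_r$ obeys the bound in \eqref{eq-brerr}.
Hence
\[
\abs{e_r(\xi)}^2/N_r(\xi)\lesssim\min(\abs{u}^{2\delta'},\abs{u}^{-M}),\qquad\abs{u}=r\abs{R-\xi},
\]
and \eqref{eq-orth} follows from \eqref{eq-geom}.
To verify \eqref{eq-local} for $r\ge1/R$, we apply \eqref{eq-cluster} to the intervals $[i/r,(i+1)/r]$ and get
\[
\ip{N_r(\sqrt L)h,h}\lesssim\frac{\norm{h}_1^2}{\mu(Q)}\sum_{i\ge0}\frac{(rR)^{-2\delta}(1+i)^{2\delta}}{(1+\abs{i-rR})^{M}}\lesssim\frac{\norm{h}_1^2}{\mu(Q)},
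\]
because $1+i\le2rR(1+\abs{i-rR})$ and $M>2\delta+1$.
This proves the first assertion.

In the two examples, \eqref{eq-doubling} and \eqref{eq-gauss} are classical.
On $\bR^n$, Plancherel's theorem bounds the left-hand side of \eqref{eq-cluster} by $Cr^{-1}(s+1/r)^{n-1}\norm{h}_1^2$, which is \eqref{eq-cluster} with $2\delta=n-1$.
On a closed manifold, H\"ormander's estimate for the spectral function \cite{Ho68} gives
\[
\norm{\one_{[s,s+1]}(\sqrt{-\Delta})}_{L^1\to L^2}^2\le C(1+s)^{n-1}.
\]
Since $r\le3\diam X$, we can cover $[s,s+1/r]$ by at most $C/r$ intervals of unit length, and the same bound follows.
\qed

\subsection{Proof of Theorems~\ref{thm-mult} and \ref{thm-riesz}}
We shall show that $[Wm(\sqrt L)]\lesssim1$ if $m$ satisfies \eqref{eq-symbol} and $m(0)=0$.
Taking $\sigma=0$ and $m=c\one_{(0,\infty)}$ then gives Theorem~\ref{thm-riesz}.
Taking $\gamma=0$ gives Theorem~\ref{thm-mult}: the projection onto $\ker L$ is the strong limit of $e^{-tL}$ as $t\to\infty$, these operators are uniformly bounded on $L^1(X)$, and so the value $m(0)$ is harmless by Lemma~\ref{lem-soft}.

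Let $F_j(\xi)=\abs{\xi}^{-\gamma}\psi(2^{-j}\abs{\xi})m(\abs{\xi})$ and
\[
a_{j,r}=\min\left\{\left(\frac{2^jr}{\omega_j}\right)^{n/2},\ \left(\frac{2^jr}{\omega_j}\right)^{n/2-\alpha}\right\}\le1.
\]
We have
\begin{equation}\label{eq-schur}
\sup_j\sum_{r\in\cR}a_{j,r}+\sup_r\sum_{j\in\bZ}a_{j,r}\lesssim1.
\end{equation}
Indeed, the first sum is controlled by \eqref{eq-geom}.
In the second one, $2^j/\omega_j\sim2^j$ when $\sigma2^{j\theta}\le1$ and $2^j/\omega_j\sim\sigma^{-1}2^{j(1-\theta)}$ otherwise.
Both sequences are geometric, with ratio different from one since $\theta\ne1$.

For $t:=2^jr\ge1$ and $\xi\ge0$, we set $E_{j,r}(\xi)=\xi^\gamma(F_j-F_j*\rho_r)(\xi)$.
If $2^{j-2}\le\xi\le2^{j+2}$, then scaling, \eqref{eq-symbol}, and the vanishing of the moments of $\rho$ give
\[
\abs{E_{j,r}(\xi)}\lesssim\min\bigl(\omega_j^{-n/2},\,t^{-\alpha}\omega_j^{\alpha-n/2}\bigr)=t^{-n/2}a_{j,r}.
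\]
For all other $\xi\ge0$, the distance from $\xi$ to the support of $F_j$ is comparable to $2^j+\xi$, and the decay of $\rho$ gives
\[
\abs{E_{j,r}(\xi)}\le C_N\,\omega_j^{-n/2}t^{-N}(1+2^{-j}\xi)^{-N}
\]
for every $N$.
Since $\omega_j^{-n/2}t^{-\alpha}\le t^{-n/2}a_{j,r}$, the two estimates combine into
\begin{equation}\label{eq-E}
\abs{E_{j,r}(\xi)}\lesssim(2^jr)^{-n/2}a_{j,r}\,(1+2^{-j}\xi)^{-M}\chi_{j,r}(\xi),
\end{equation}
where $\chi_{j,r}(\xi)=1$ on $[2^{j-2},2^{j+2}]$ and $\chi_{j,r}(\xi)=(2^jr+r\xi)^{-1}$ elsewhere.
The right-hand side of \eqref{eq-E} is nonincreasing in $r$ and tends to zero uniformly as $r\to\infty$.

Fix $J\ge1$. From now on, all sums in $j$ are restricted to $\abs{j}\le J$.
For $r_0\ge2^J$, let
\[
m_0(\xi)=\xi^\gamma\sum_j(F_j*\rho_{r_0})(\xi).
\]
If we let first $r_0\to\infty$ and then $J\to\infty$, the operators $m_0(\sqrt L)$ converge strongly to $m(\sqrt L)$.
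By Lemma~\ref{lem-soft}, it is therefore enough to bound $[Wm_0(\sqrt L)]$ when $r_0$ is so large that $\abs{m_0}\le3$.
This operator is bounded on $L^1(X)$ by Lemma~\ref{lem-spec}(iii).
We apply Lemma~\ref{lem-mult} to $m_0$ with
\begin{align*}
s_r(\xi)&=\bigl(1-\Phi(r\xi)\bigr)\sum_{2^jr\ge1}(F_j*\rho_{\min(r,r_0)})(\xi),\\
N_r(\xi)&=\Psi(r\xi)+\sum_{2^jr\ge1}N_{j,r}(\xi),\qquad N_{j,r}(\xi):=(2^jr)^{-n}a_{j,r}\Psi(2^{-j}\xi).
\end{align*}
Both functions belong to $\cB_{2r}$.
If $\ell(Q)=r$, $y\in Q$, and $2^jr\ge1$, then $V(y,2^{-j})^{-1}\lesssim(2^jr)^n\mu(Q)^{-1}$.
Hence \eqref{eq-local} follows from Lemma~\ref{lem-spec}(ii) and \eqref{eq-schur}.

It remains to prove \eqref{eq-orth}.
As $e_r(0)=0$, we may assume that $\xi>0$.
We write $e_r=e_r'+\sum_{2^jr\ge1}e_{j,r}$, where
\begin{align*}
e_r'(\xi)&=\bigl(1-\Phi(r\xi)\bigr)\sum_{2^jr<1}\bigl(\xi^\gamma F_j(\xi)-E_{j,r_0}(\xi)\bigr),\\
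e_{j,r}(\xi)&=\bigl(1-\Phi(r\xi)\bigr)\bigl(E_{j,\min(r,r_0)}(\xi)-E_{j,r_0}(\xi)\bigr).
\end{align*}
By \eqref{eq-E},
\[
\abs{e_r'(\xi)}\lesssim\min\bigl(1,(r\xi)^2\bigr)\sum_{2^jr<1}(1+2^{-j}\xi)^{-M}\lesssim\min\bigl(r\xi,(r\xi)^{-M}\bigr).
\]
Also, $e_{j,r}=0$ if $r\ge r_0$, and otherwise $\abs{e_{j,r}(\xi)}$ is at most a constant times $\min(1,r\xi)$ times the right-hand side of \eqref{eq-E}.
By the Cauchy--Schwarz inequality,
\begin{align*}
\frac{\abs{e_r(\xi)}^2}{N_r(\xi)}
&\le\frac{\abs{e_r'(\xi)}^2}{\Psi(r\xi)}+\sum_{2^jr\ge1}\frac{\abs{e_{j,r}(\xi)}^2}{N_{j,r}(\xi)}\\
&\lesssim\min\bigl(r\xi,(r\xi)^{-1}\bigr)+\min(1,r\xi)\sum_{2^jr\ge1}a_{j,r}\,\chi_{j,r}(\xi)^2.
\end{align*}
There are at most five indices $j$ with $2^{j-2}\le\xi\le2^{j+2}$, and their contribution is summable in $r$ by \eqref{eq-schur}.
The other indices contribute at most
\[
\min(1,r\xi)\sum_{2^jr\ge1}(2^jr+r\xi)^{-2}\lesssim\min\bigl(r\xi,(r\xi)^{-1}\bigr).
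\]
Thus \eqref{eq-orth} follows from \eqref{eq-geom}, and the proof is complete.
\qed

\section{Holomorphic functional calculus}\label{sec3}
In this section, $X$ still satisfies \eqref{eq-doubling}, but $L$ is not assumed to be self-adjoint.
Finite propagation speed is then unavailable, and we use conditions (a) and (b) of Proposition~\ref{prop-crit} with their tails.
For scalar functions, the following result is due to Duong and Robinson~\cite{DR96}; see also \cite{DM99}.
We write $\Sigma_\nu=\{z\ne0:\abs{\arg z}<\nu\}$.

\begin{theorem}\label{thm-holo}
Let $0<\nu<\nu'<\frac\pi2$.
Let $L$ be an injective sectorial operator on $L^2(X)$ of angle less than $\nu$ which has a bounded $H^\infty(\Sigma_{\nu'})$ functional calculus.
Suppose that for $\abs{\arg z}\le\frac\pi2-\nu$ the kernel of $e^{-zL}$ satisfies the bound \eqref{eq-gauss} with $t=\abs{z}$.
Then
\[
[m(L)]\le C\norm{m}_\infty,\quad\forall m\in H^\infty(\Sigma_{\nu'}),
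\]
where $C$ is independent of $m$.
\end{theorem}
\begin{proof}
We normalize $\norm{m}_\infty=1$.
Let $H_0^\infty$ be the class of holomorphic functions on $\Sigma_{\nu'}$ that are $O(\min(\abs{w},\abs{w}^{-1})^\epsilon)$ for some $\epsilon>0$.
The functions $m_i(w)=m(w)(w/(1+w)^2)^{1/i}$ belong to $H_0^\infty$ and are bounded by one, and $m_i(L)\to m(L)$ strongly by the convergence lemma of \cite{Mc86}.
By Lemma~\ref{lem-soft}, we may thus assume that $m\in H_0^\infty$.

Fix $\nu''\in(\nu,\nu')$ and let $\Gamma_\pm$ be the rays $\arg z=\pm(\frac\pi2-\nu)$.
When $\arg w=\pm\nu''$, we have $(L-w)^{-1}=\int_{\Gamma_\pm}e^{zw}e^{-zL}\,dz$.
Inserting this into the Cauchy integral for $F(L)$, where $F\in H_0^\infty$, we get
\[
F(L)=\sum_\pm\int_{\Gamma_\pm}k_\pm(z)e^{-zL}\,dz,\qquad
\abs{k_\pm(z)}\le\int_0^\infty e^{-c\abs{z}s}\abs{F(se^{\pm i\nu''})}\,ds,
\]
with $c=\sin(\nu''-\nu)>0$.
The functions $k_\pm$ are integrable on $\Gamma_\pm$, so $m(L)$ is bounded on $L^1(X)$.

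For a cube $Q$ with $\ell(Q)=r$, we take
\[
A_Q=e^{-r^2L},\qquad S_Q=m(L)(1-e^{-r^2L}),\qquad R_Q=U_Q=0.
\]
Condition (a) follows from the Gaussian bound.
For $F(w)=m(w)(1-e^{-r^2w})$ we have $\abs{F(w)}\le r^2\abs{w}$, and hence $\abs{k_\pm(z)}\lesssim r^2\abs{z}^{-2}$.
By \eqref{eq-doubling}, the kernel of $S_Q$ is therefore bounded by a constant times
\[
\int_0^\infty\frac{r^2}{t^2\,V(y,\sqrt t)}\exp\left(-\frac{d(x,y)^2}{C_0t}\right)dt\lesssim\frac{r^2}{d(x,y)^2\,V(y,d(x,y))}.
\]
With $\kappa=4$, the $l$th term of the sum in (b) is thus $O(4^{-l})$, and Proposition~\ref{prop-crit} applies.
\end{proof}

\section{An application}\label{sec4}
Let $n\ge2$ be an integer and let $\vartheta$ be a real antisymmetric $n\times n$ matrix.
The quantum torus $\bT^n_\vartheta$ is the von Neumann algebra generated by unitaries $u_1,\ldots,u_n$ with $u_ju_l=e^{2\pi i\vartheta_{jl}}u_lu_j$.
Its normalized trace $\tau$ vanishes on $u^k=u_1^{k_1}\cdots u_n^{k_n}$ for $k\in\bZ^n\setminus\{0\}$.
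The Bochner--Riesz means of $a\in L^1(\bT^n_\vartheta)$ are
\[
B_R^\delta a=\sum_{k\in\bZ^n}\left(1-\frac{\abs{k}^2}{R^2}\right)_+^\delta\tau\bigl((u^k)^*a\bigr)\,u^k.
\]
Chen, Xu, and Yin~\cite{CXY13} showed that they converge to $a$ in $L^1$ when $\delta>\frac{n-1}2$.
At the critical index this is false already for $\vartheta=0$.
The transference method of \cite{CXY13} turns Theorem~\ref{thm-br} into the following substitute.

\begin{corollary}\label{cor-torus}
Let $\delta=\frac{n-1}2$. For all $a\in L^1(\bT^n_\vartheta)$ and $R,\lambda>0$, we have
\[
\tau\{\abs{B_R^\delta a}>\lambda\}\le\frac{C(n)}\lambda\,\norm{a}_1.
\]
Moreover, $\sup_{\lambda>0}\lambda\,\tau\{\abs{B_R^\delta a-a}>\lambda\}\to0$ as $R\to\infty$.
\end{corollary}
\begin{proof}
Let $X=(\bR/2\pi\bZ)^n$ with the normalized Haar measure, $L=-\Delta$, and $\cM=\bT^n_\vartheta$.
For $x\in X$, let $\pi_x$ be the trace preserving automorphism of $\cM$ determined by $\pi_x(u^k)=e^{ik\cdot x}u^k$.
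The function $\tilde a(x)=\pi_x(a)$ has the same distribution as $a$.
If $a$ is a finite linear combination of the $u^k$, then $(1-L/R^2)_+^\delta\tilde a=(B_R^\delta a)^{\sim}$, and the inequality follows from Theorem~\ref{thm-br}.
Such $a$ are dense in $L^1$ and $B_R^\delta$ is bounded on $L^1$ for fixed $R$, so the inequality holds in general.
Since $B_R^\delta a\to a$ in norm on this dense set, the last assertion follows from the inequality and \eqref{eq-sum}.
\end{proof}

\begin{corollary}\label{cor-schur}
Let $m(\xi)=(1-\xi^2/R^2)_+^{(n-1)/2}$, or let $m$ be as in Theorem~\ref{thm-mult}.
If $a=(a_{kl})$ is a trace class operator on $\ell^2(\bZ^n)$, then the matrix $a'=(m(\abs{k-l})a_{kl})$ satisfies
\[
s_i(a')\le C\,i^{-1}\tr\abs{a},\quad i=1,2,\ldots,
\]
where $C$ depends only on $n$ in the first case, and only on $n$, $\alpha$, and $\theta$ in the second.
\end{corollary}
\begin{proof}
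We keep $X$ and $L$ from the previous proof, let $\cM$ be the algebra of all bounded operators on $\ell^2(\bZ^n)$, and set $\tilde a(x)=(e^{i(k-l)\cdot x}a_{kl})$.
Then $\tilde a(x)$ is unitarily equivalent to $a$, and $m(\sqrt L)\tilde a(x)$ is unitarily equivalent to $a'$.
Theorems~\ref{thm-br} and \ref{thm-mult} therefore give $\#\{i:s_i(a')>\lambda\}\le C\lambda^{-1}\tr\abs{a}$ for all $\lambda>0$.
\end{proof}

\end{document}
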